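\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title{On the local limit theorem for non-symmetric random walks on non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider irreducible aperiodic random walks on arbitrary countable non-amenable groups, with no symmetry or moment assumption. We prove that $n^{3/2}\rho^{-n}p_n(x,y)$ always converges to a finite limit, where $\rho$ is the spectral radius. The proof rests on generating functions of marked paths. We first show that the dominant singularity of the Green function is either asymptotically a square root or weaker than a square root. We then pass to the coefficients by means of an anti-concentration estimate for the length of a closed path, which takes the place of the spectral theorem.
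\end{abstract}

\section{Introduction}

The subject of this paper is the asymptotic behaviour of random walks on non-amenable groups. Such a walk is obtained by multiplying independent group elements with a common law $\mu$. Its return probability $\mu^{*n}(e)$ is a weighted count of the words of length $n$ which represent the identity. This count decays exponentially, at a rate $\rho<1$ called the spectral radius, and the local limit problem asks for the subexponential factor.

In many cases the answer is $\mu^{*n}(e)\sim C\rho^nn^{-3/2}$, as in the enumeration of trees. This was shown for free groups by Gerl and Woess \cite{GW} and Lalley \cite{La}. For symmetric finitely supported measures it was extended to cocompact Fuchsian groups by Gou\"ezel and Lalley \cite{GL}, to non-elementary hyperbolic groups by Gou\"ezel \cite{Go}, and, under a non-degeneracy condition, to relatively hyperbolic groups by Dussaule \cite{Du}. Faster decay occurs as well, for instance on certain free products \cite{Ca}. All these proofs use the geometry of the group. For general non-amenable groups the classical result is that of Guivarc'h \cite{Gu}, namely $\sum_n\rho^{-n}\mu^{*n}(e)<\infty$. A folklore conjecture, recorded by Tang \cite[Conjecture~1.1]{Ta}, predicts the bound $O(\rho^nn^{-3/2})$ for simple random walk on transient transitive graphs. Tang proves it in the presence of an amenable non-unimodular transitive group of automorphisms and points to non-amenable Cayley graphs as an open case.

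Dropping the symmetry of $\mu$ creates a further difficulty. For symmetric $\mu$ the sequence $\rho^{-2n}\mu^{*2n}(e)$ is monotone by the spectral theorem, so it can be read off from the behaviour of its generating function on the real axis. This is how the proofs in \cite{GL,Go} conclude. For non-symmetric $\mu$ no such monotonicity is available, and the generating function is in general not known to continue analytically beyond its disc of convergence. Thus neither Tauberian theorems nor singularity analysis apply directly.

Here we prove that $n^{3/2}\rho^{-n}\mu^{*n}(x)$ converges to a finite limit for every irreducible aperiodic $\mu$ on every countable non-amenable group. So the exponent $3/2$ is extremal with or without symmetry, and whenever it is attained along a subsequence, a full local limit theorem holds. The limit can be zero, and in that case we do not determine the true order of decay.

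Several of our tools have a history. Comparing the first two derivatives of the Green function is the strategy of \cite{GL,Go}. Taking the geometric mean of two positive supersolutions is the standard way of producing Hardy weights, see \cite{DFP,KPP}. Bounding a counting sequence by joining the objects it counts is familiar from lattice polygons \cite{Ma}, and the supremum argument in Proposition~\ref{prop:window} is modelled on \cite[Lemma~2.5]{Go}. The use of characteristic functions for anti-concentration goes back to Esseen \cite{Es}.

We proceed in the following order. Section~\ref{sec:paths} contains the definitions, the main theorem and some basic inequalities. In Section~\ref{sec:sing} we determine the dominant singularity of the Green function. Section~\ref{sec:length} deals with the distribution of the length of a path, and in Section~\ref{sec:asympt} we combine the two parts. Some open questions are collected in Section~\ref{sec:concl}.

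\section{A description by marked paths}\label{sec:paths}

\subsection{The counting problem}

Let $\Gamma$ be a countable group with identity $e$. A probability measure $\mu$ on $\Gamma$ is \emph{irreducible} if its support generates $\Gamma$ as a semigroup, and \emph{aperiodic} if the integers $n$ with $\mu^{*n}(e)>0$ have greatest common divisor $1$. We set $\rho=\limsup_n\mu^{*n}(e)^{1/n}$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be non-amenable and let $\mu$ be irreducible and aperiodic. Then for every $x\in\Gamma$ the limit
\[
C(x)=\lim_{n\to\infty}n^{3/2}\rho^{-n}\mu^{*n}(x)
\]
exists and is finite. Either all the numbers $C(x)$ are positive or all of them are zero.
\end{theorem}

\begin{remark}
If $\mu$ has period $d$, the theorem applies to $\mu^{*d}$ on a subgroup of index $d$. Hence $\mu^{*n}(e)=O(\rho^nn^{-3/2})$ for every irreducible $\mu$. This contains the conjecture quoted above for non-amenable Cayley graphs.
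\end{remark}

The last sentence of the theorem follows from the first, since $\mu^{*(n+k)}(xy)\ge\mu^{*n}(x)\mu^{*k}(y)$. By Gerl's ratio limit theorem \cite{Ge} (see also \cite[Theorem~1]{Wo2}), $\mu^{*(n+1)}(x)/\mu^{*n}(x)\to\rho$ for irreducible aperiodic $\mu$. We may therefore replace $\mu$ by a convolution power and assume $\mu(e)>0$. Put
\[
q=\mu/\rho,\qquad p_n(x,y)=q^{*n}(x^{-1}y),\qquad u_n=p_n(e,e),\qquad h_n=(n+1)u_n .
\]
Then $u_n\le1$ and $u_n^{1/n}\to1$. Every finite set lies in the support of some $q^{*\ell}$.

The notation $A\lesssim B$ means $A\le CB$ with a constant depending only on $q$ and on the data which have been fixed. In partic, $p_n(x,y)\lesssim u_{n+\ell}$ for fixed $x,y$ and suitable $\ell$.

\subsection{Generating functions associated with marked paths}

For $0<z<1$ a path $\pi=(\pi_0,\dots,\pi_n)$ has the weight $z^n\prod_iq(\pi_{i-1}^{-1}\pi_i)$. The total weight of the paths from $x$ to $y$ is the Green function $G(x,y)=G_z(x,y)=\sum_nz^np_n(x,y)$. A \emph{marked path} from $x$ to $y$ is a pair $(\pi,\pi')$ of paths from $x$ to some point $v$, the mark, and from $v$ to $y$. Marked paths have total weight
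\[
H_{xy}(z)=\sum_vG(x,v)G(v,y)=\sum_n(n+1)p_n(x,y)z^n .
\]
We write $K(x,y)=G(x,y)G(y,x)$ and
\[
H=H_{ee}=\sum_vK(e,v),\qquad T=\sum_{v,v'}G(e,v)G(v,v')G(v',e)=H+\tfrac z2H',\qquad \kappa=\frac{T}{H^3}.
\]
We denote by $k$ the probability measure $K(e,\cdot)/H$. For $0<t\le1$ we also need
\[
I^{xy}_z(t)=\sum_bG_{tz}(x,b)G_z(b,y)=\sum_nz^np_n(x,y)(1+t+\dots+t^n).
\]
Note that $I_z^{xy}(1)=H_{xy}(z)$, and that for $t<1$
\begin{equation}\label{eq:I}
I^{xy}(t):=\lim_{z\uparrow1}I^{xy}_z(t)=\frac1{1-t}\int_t^1H_{xy}(z)\,dz .
\end{equation}
The superscript is omitted when $x=y=e$.

\subsection{Superharmonic functions and their separation}

Let $Q\varphi(x)=\sum_sq(s)\varphi(xs)$, and let $\cS_z$ be the set of functions $\varphi>0$ with $zQ\varphi\le\varphi$. It contains $G_v=G(\cdot,v)$ and is closed under minima, geometric means and left translations. Irreducibility gives the Harnack inequality: for $z\ge1/4$ and $\varphi\in\cS_z$, the ratio $\varphi(xs)/\varphi(x)$ lies between two positive constants depending only on $s$.

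\begin{definition}
Let $E\subset\Gamma$ be finite and $\delta>0$. For positive functions $\varphi,\psi$ we set $\sigma_x(\varphi,\psi)=1$ if
\[
\Bigl|\log\frac{\varphi(xs)}{\varphi(x)}-\log\frac{\psi(xs)}{\psi(x)}\Bigr|>\delta\quad\text{for some }s\in E,
\]
and $\sigma_x(\varphi,\psi)=0$ otherwise. In the first case $\varphi$ and $\psi$ are called $(E,\delta)$-\emph{separated} at $x$.
\end{definition}

The next lemma is the only place where non-amenability is used.

\begin{lemma}\label{lem:shift}
There are finite sets $E_0,B$ and numbers $\delta_0>0$, $z_0\in[1/2,1)$ with the following property. For every $\varphi\in\cS_{z_0}$ and every $\psi>0$ there is $a\in B$ such that $\varphi(a\,\cdot)$ and $\psi$ are $(E_0,\delta_0)$-separated at $e$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $\varphi_j,\psi_j$ with $E_0=B$ increasing to $\Gamma$, $\delta_0\to0$, $z_0\to1$ and $\varphi_j(e)=1$. By the Harnack inequality a subsequence of $\varphi_j$ converges pointwise to some $\varphi>0$, and $Q\varphi\le\varphi$ by Fatou's lemma. Both $\varphi(as)/\varphi(a)$ and $\varphi(s)$ are the limit of $\psi_j(s)/\psi_j(e)$, so $\varphi$ is a homomorphism. Hence $m=q\varphi$ has mass at most $1$ and $m^{*n}(e)=u_n$.

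Let $\check m(s)=m(s^{-1})$. The symmetric measure $\check m*m$ has generating support, because $m(e)>0$. By Kesten's theorem \cite{Ke} its convolution operator on $\ell^2(\Gamma)$ has norm less than $1$. So $u_n$ decays exponentially, which is a contradiction.
\end{proof}

We write $\sigma^0$ for $(E_0,\delta_0)$-separation and assume $z\ge z_0$ from now on. We have $G_{a^{-1}v}=G_v(a\,\cdot)$, and $K(e,a^{-1}v)=K(a,v)\gtrsim K(e,v)$ for $a\in B$. Replacing each $v$ by a suitable $a^{-1}v$ is a map which is at most $|B|$-to-one. Thus for all $V\subset\Gamma$ and $\psi>0$
\begin{equation}\label{eq:shift}
\sum_{v\in B^{-1}V}K(e,v)\,\sigma^0_e(G_v,\psi)\gtrsim\sum_{v\in V}K(e,v).
\end{equation}

\begin{lemma}\label{lem:hell}
Fix $E$ and $\delta$. There is $\lambda_0>0$ such that the following holds for $1/2\le z\le1$. Let $(f_n)_{n\ge0}$ be positive functions with $zQf_{n+1}\le f_n$ and $|\log(f_{n+1}/f_n)|\le\lambda_0$, and let $(g_n)_{n\ge0}$ satisfy the same conditions. Then
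\[
\sum_{n,y}z^np_n(x,y)\sqrt{f_ng_n}(y)\,\sigma_y(f_n,g_n)\lesssim\sqrt{f_0g_0}(x).
\]
\end{lemma}

\begin{proof}
Choose $\ell$ with $q^{*\ell}>0$ on $E$, and $\lambda_0\le\min(\log2,\delta/(4\ell))$. Then $f_n,g_n\in\cS_{1/4}$. Put $F_n=\sqrt{f_ng_n}$, $a_s=f_{n+\ell}(ys)/f_n(y)$ and $b_s=g_{n+\ell}(ys)/g_n(y)$. We have
\[
\frac{z^\ell Q^\ell F_{n+\ell}(y)}{F_n(y)}=z^\ell\sum_sq^{*\ell}(s)\sqrt{a_sb_s}\le1-\frac{z^\ell}2\sum_sq^{*\ell}(s)\bigl(\sqrt{a_s}-\sqrt{b_s}\bigr)^2 .
\]
If $\sigma_y(f_n,g_n)=1$, then $|\log(a_s/b_s)|\ge\delta/2$ for some $s\in E$, and $a_s,b_s\gtrsim1$ by the Harnack inequality. Hence $z^\ell Q^\ell F_{n+\ell}\le(1-c\,\sigma(f_n,g_n))F_n$ with $c>0$. Iterating along $n=j,j+\ell,\dots$ bounds the corresponding part of the sum by $c^{-1}z^jQ^jF_j(x)\le c^{-1}F_0(x)$. Now sum over $0\le j<\ell$.
\end{proof}

In particular, for $\varphi,\psi\in\cS_z$,
\begin{equation}\label{eq:hell}
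\sum_yG(x,y)\sqrt{\varphi\psi}(y)\,\sigma_y(\varphi,\psi)\lesssim\sqrt{\varphi\psi}(x).
\end{equation}
Applying this to two functions which are separated at $x=e$, as provided by Lemma~\ref{lem:shift}, recovers Guivarc'h's result $\gamma:=\sum_nu_n<\infty$. Cutting paths at their first visit to $y$ gives the standard inequality (see \cite{Wo})
\begin{equation}\label{eq:first}
G(x,y)\varphi(y)\le\gamma\,\varphi(x)\qquad(\varphi\in\cS_z).
\end{equation}
Using it for $\sqrt{\varphi\psi}$, together with \eqref{eq:hell}, we get
\begin{equation}\label{eq:cross}
\sum_yG(x,y)^2\varphi(y)\psi(y)\,\sigma_y(\varphi,\psi)\lesssim\varphi(x)\psi(x).
\end{equation}

\begin{remark}\label{rem:mirror}
The measure $\check q(s)=q(s^{-1})$ satisfies the same assumptions as $q$ and has the same $u_n$, $K$, $H$ and $T$. So every statement has a \emph{mirror image}, in which paths are reversed and $G_v$ is replaced by $G^v=G(v,\cdot)$.
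\end{remark}

\subsection{Contacts}

Fix separation parameters $(E,\delta)$.

\begin{definition}
A \emph{contact} of a marked path $(\pi,\pi')$ from $x$ to $y$ with mark $v$ is a pair $(i,j)$ such that $\pi_i=\pi'_j$. It is \emph{good} if $G_v$ and $G_y$ are separated at the point $\pi_i$. We set $Z_t=\sum t^i$, the sum being over all good contacts.
\end{definition}

A contact at a point $b$ cuts the marked path into a path from $x$ to $b$ and a \emph{lasso}, that is, a triple of paths $b\to v\to b\to y$. The lassos from $b$ to $y$ have total weight $H\,G(b,y)$. Joining the last two paths, we regard a lasso as a marked path from $b$ to $y$. Brackets $\langle\cdot\rangle$ denote weighted sums over the class of objects under consideration.

\begin{lemma}\label{lem:lasso}
There is a constant $C_1=C_1(E,\delta)$ such that, for $t,t'\in(0,1]$:
\begin{itemize}
\item[(i)] for lassos from $b$ to $y$ we have $\langle Z_t\rangle\le(I_z(t)+C_1)\,H\,G(b,y)$;
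\item[(ii)] for marked paths from $x$ to $y$ we have $\langle Z_tZ_{t'}\rangle\le(I_z(t)+I_z(t')+2C_1)\,H\,I_z^{xy}(tt')$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Contacts between the first and the second path contribute at most
\[
\sum_{b',v}G_{tz}(b,b')K(b',v)G(b',b)\,G(b,y)=I_z(t)\,H\,G(b,y).
\]
Good contacts between the first and the third path contribute at most
\[
\sum_vG(v,b)\sum_{b'}G(b,b')^2G(b',v)G(b',y)\,\sigma_{b'}(G_v,G_y)\lesssim H\,G(b,y),
\]
by \eqref{eq:cross}.

(ii) Of two contacts, cut at one with the smaller index $i$. The other one is then a contact of the lasso, and (i) applies.
\end{proof}

\section{The dominant singularity of the Green function}\label{sec:sing}

In this section we prove the following result.

\begin{theorem}\label{thm:sing}
For all $x,y\in\Gamma$ the function $\sqrt{1-z}\,H_{xy}(z)$ has a finite limit as $z\uparrow1$.
\end{theorem}

Since $H_{xy}\lesssim H$, there is nothing to prove if $H$ is bounded. Throughout this section we therefore assume that $H(z)\to\infty$, and hence $I(t)\to\infty$.

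\subsection{A first inequality for triangles}

Set $\Theta_x(v,v')=G(v,v')/(G(v,x)G(x,v'))$. By \eqref{eq:first} we have $\Theta_x\ge1/\gamma$. Set also
\[
\Delta(v_1,v_2,v_3)=\sqrt{K(v_1,v_2)K(v_2,v_3)K(v_3,v_1)} .
\]
This is the geometric mean of the weights of the two oriented triangles on $v_1,v_2,v_3$. So its sum over two of the arguments is at most $T$.

\begin{lemma}\label{lem:tripod}
We have $\sum_{v,v'}k(v)k(v')\Theta_e(v,v')^{1/2}\lesssim\kappa$. In particular, $\kappa\gtrsim1$.
\end{lemma}

\begin{proof}
By \eqref{eq:hell},
\[
\sqrt{G(e,v_1)G(e,v_2)}\gtrsim\sum_xG(e,x)\sqrt{G(x,v_1)G(x,v_2)}\;\sigma^0_x(G_{v_1},G_{v_2}).
\]
Multiply by the four remaining factors of $\Delta(e,v_1,v_2)$. Write $G(v_2,e)=G(v_2,x)G(x,e)\Theta_x(v_2,e)$, and bound the other three factors from below by \eqref{eq:first} with intermediate point $x$. This gives
\[
\Delta(e,v_1,v_2)\gtrsim\sum_xK(x,e)K(x,v_1)K(x,v_2)\,\Theta_x(v_2,e)^{1/2}\,\sigma^0_x(G_{v_1},G_{v_2}).
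\]
By \eqref{eq:shift}, summing the right-hand side over $v_1$ produces a factor $\gtrsim H$. Now sum over $v_2$ and translate $x$ to $e$.
\end{proof}

\subsection{Separation is typical}

The constant in \eqref{eq:shift} is too weak for an exact asymptotic result. We now show that it can be brought close to $1$ by enlarging $E$.

\begin{lemma}\label{lem:max}
Let $\Lambda\ge2$, let $D$ be finite and $E=BD^{-1}D$. Let $A$ be the set of all $v$ such that $K(y,v)\le\Lambda K(e,v)$ for every $y\in E$. Then
\[
k(A)\sum_{x\in D}K(e,x)\lesssim\log\Lambda,
\]
with a constant independent of $D$ and $\Lambda$.
\end{lemma}

\begin{proof}
We first claim that for all $v$ and $s>0$
\begin{equation}\label{eq:level}
\sum_{x:\ s\le K(x,v)\le2s}K(e,x)K(x,v)\,\sigma^0_x(G_v,G_e)\lesssim K(e,v).
\end{equation}
For $x$ in this sum, \eqref{eq:first} gives $G(x,e)/G(x,v)\le\gamma G(v,e)/s$. Let $\psi=\min(G_e,\,CG(v,e)s^{-1}G_v)\in\cS_z$. If $C$ is large, the Harnack inequality shows that $\psi=G_e$ at $x$ and on $xE_0$. Moreover,
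\[
K(e,x)K(x,v)=G(e,x)\sqrt{G(x,v)\psi(x)}\cdot\sqrt{K(x,v)\,G(v,x)G(x,e)},
\]
and the last root is at most $\sqrt{2s\gamma G(v,e)}$. By \eqref{eq:hell}, the remaining sum is $\lesssim\sqrt{G(e,v)\psi(e)}\lesssim G(e,v)\sqrt{G(v,e)/s}$. This proves \eqref{eq:level}.

Next let $x,y\in D$ and $v=xa^{-1}v'$ with $a\in B$ and $v'\in A$. Then
\[
K(y,v)=K(ax^{-1}y,v')\le\Lambda K(e,v')\lesssim\Lambda K(a,v')=\Lambda K(x,v).
\]
So, for fixed $v$, the values $K(x,v)$ with $x\in D$ and $v\in xB^{-1}A$ occupy $O(\log\Lambda)$ dyadic intervals. From \eqref{eq:level} we obtain
\[
\sum_{x\in D}K(e,x)\sum_{v\in xB^{-1}A}K(x,v)\,\sigma^0_x(G_v,G_e)\lesssim H\log\Lambda .
\]
By \eqref{eq:shift}, the inner sum is $\gtrsim Hk(A)$.
\end{proof}

\begin{prop}\label{prop:atom}
Let $\eps>0$ and $\kappa_0<\infty$. There is a finite set $E$ such that, for all $z$ close enough to $1$ with $\kappa(z)\le\kappa_0$ and for every $\psi>0$,
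\[
k\{v:\ G_v\text{ and }\psi\text{ are not $(E,1)$-separated at }e\}\le\eps,
\]
and the same holds with $G^v$ in place of $G_v$.
\end{prop}

\begin{proof}
Take $E$ and $A$ as in Lemma~\ref{lem:max}, and let $V$ be the set in the statement. For $v\in V\setminus A$ choose $y\in E$ with $K(y,v)>\Lambda K(e,v)$. For every $v'\in V$ the ratios $G(y,v')/G(e,v')$ and $G(y,v)/G(e,v)$ differ by a factor of at most $\exp(2)$. Hence, by \eqref{eq:first},
\[
\Theta_e(v,v')\ge\frac{G(v,y)G(y,v')}{\gamma\,G(v,e)G(e,v')}\gtrsim\frac{K(y,v)}{K(e,v)}>\Lambda .
\]
Lemma~\ref{lem:tripod} yields $(k(V)-k(A))\,k(V)\lesssim\kappa_0\Lambda^{-1/2}$.

First choose $\Lambda$ large. Since $H\to\infty$, we can then choose $D$ such that $k(A)\le\eps/2$ for all $z$ near $1$. This gives $k(V)\le\eps$. Finally, enlarge $E$ so that it also serves for the mirror image.
\end{proof}

\subsection{Comparison of different scales}

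A second moment bound at a single scale loses a constant factor. The loss disappears if we average over many scales which are far apart.

\begin{lemma}\label{lem:cs}
Let $0<\eps<1/100$, $a>0$ and $J\ge1/\eps$. Let $f_1,\dots,f_J$ be nonnegative functions on a measure space such that $\int f_j\ge(1-13\eps)a$, $\int f_j^2\le5a$, and $\int f_if_j\le(1+8\eps)a$ for $i\ne j$. Then the space has total mass at least $(1-40\eps)a$.
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality to $f_1+\dots+f_J$ and the constant $1$.
\end{proof}

\begin{prop}\label{prop:sharp}
We have
\[
\liminf_{z\uparrow1}\kappa(z)\ \ge\ \limsup_{t\uparrow1}\frac1{(1-t)I(t)^2}.
\]
\end{prop}

\begin{proof}
Suppose that some number $a$ lies strictly between the two sides, the left one being smaller. Let $z\uparrow1$ along a sequence on which $\kappa(z)$ tends to its lower limit. Fix a small $\eps>0$ and use $(E,1)$-separation, with $E$ given by Proposition~\ref{prop:atom} for $\kappa_0=a$.

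A \emph{triangle} is a triple of paths $\pi^1\colon v_1\to v_2$, $\pi^2\colon v_2\to v_3$ and $\pi^3\colon v_3\to v_1$, taken up to left translation. Triangles have total weight $T$. A \emph{left contact} is a pair of times at which $\pi^1$ and $\pi^3$ are at the same point $x$, and a \emph{right contact} is a pair of times at which $\pi^1$ and $\pi^2$ are at the same point $y$. We call them \emph{admissible} if, respectively,
\[
\sigma_x(G^{v_1},G^{v_3})=\sigma_x(G_{v_1},G_{v_2})=1,\qquad
\sigma_y(G_{v_2},G_{v_3})=\sigma_y(G^{v_2},G^{v_1})=1 .
\]
Contacts are ordered by their time on $\pi^1$. A \emph{link} consists of an admissible left contact at a time $i$ and an admissible right contact at a time $i'\ge i$. Its $t$-value is $t^{i'-i}$.

\emph{First moment.} A left contact followed by a right contact cuts the triangle into three closed marked paths. They are $x\to v_1\to x$, $y\to v_2\to y$, and $x\to y\to v_3\to x$. If we ignore admissibility, the weighted sum of the $t$-values is therefore $H^2U(t)$, where
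\[
U(t)=\sum_nu_nz^n\sum_{m=0}^n(n-m+1)t^m\le\frac H{1-t}.
\]
Since $H\to\infty$, we have $U(t)\sim H/(1-t)$ for fixed $t<1$. In this sum the points $x^{-1}v_1$ and $y^{-1}v_2$ have law $k$ and are independent of each other and of the third closed path. So each of the four admissibility conditions fails for a proportion of at most $\eps$. The $t$-values of all links thus have weighted sum at least $(1-5\eps)H^3/(1-t)$ for $z$ near $1$.

\emph{Compatible pairs.} Call two links \emph{compatible} if neither right contact comes strictly before one of the left contacts. Give the first link its $t$-value and the second its $t'$-value. Cut the triangle at the later left contact $x$ and the earlier right contact $y$. We obtain a path from $x$ to $y$ carrying the factor $tt'$ per step, a lasso from $y$ to $v_3$, and a reversed lasso between $v_3$ and $x$. The other right contact is a good contact of the lasso, and the other left contact is a good contact of the reversed lasso. Each may belong to either link. By Lemma~\ref{lem:lasso}(i) and its mirror image, compatible pairs contribute at most
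\begin{equation}\label{eq:compatible}
\bigl(I(t)+I(t')+2C_1\bigr)^2\frac{H^3}{1-tt'} .
\end{equation}
In the same way, for $t=t'$ the pairs which share their left contact contribute at most $2(I(t)+C_1)H^3/(1-t)$. The same bound holds for the pairs which share their right contact.

\emph{Truncation.} The \emph{load} of a contact is the sum of the $t$-values of the links containing it. Let $F_t$ be the sum of the $t$-values of those links in which both contacts have load at most $I(t)/\eps$. Suppose $I(t)\ge C_1$. By the last two bounds and Markov's inequality, the discarded links contribute at most $8\eps H^3/(1-t)$. Hence
\begin{equation}\label{eq:firstmoment}
\langle F_t\rangle\ge(1-13\eps)\frac{H^3}{1-t}.
\end{equation}

\emph{Incompatible pairs.} Let $X$ be the weighted number of triangles with an admissible right contact $y$ followed by an admissible left contact $x$. For fixed $v_1,v_2,v_3$ the contribution to $X$ is at most
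\[
\sum_{y}G(v_1,y)G(v_2,y)G(y,v_3)\,\sigma_y(G^{v_1},G^{v_2})\sum_xG(y,x)G(x,v_1)G(x,v_2)G(v_3,x)\,\sigma_x(G_{v_1},G_{v_2}).
\]
By \eqref{eq:first} and \eqref{eq:hell}, the inner sum is
\[
\lesssim\sqrt{G(v_3,v_1)G(v_3,v_2)}\,\sqrt{G(y,v_1)G(y,v_2)}.
\]
Next, $G(v_1,y)G(y,v_2)\,G(v_2,y)G(y,v_1)\le\gamma^2K(v_1,v_2)$. The mirror image of \eqref{eq:hell} bounds the remaining sum over $y$ by a constant times $\sqrt{G(v_1,v_3)G(v_2,v_3)}$. The product of these bounds is $\Delta(v_1,v_2,v_3)$, so $X\lesssim T\le aH^3$. Because of the truncation, incompatible pairs contribute to $\langle F_tF_{t'}\rangle$ at most
\begin{equation}\label{eq:incompatible}
C_2\,I(t)I(t')H^3,
\end{equation}
where $C_2$ depends on $\eps$, $E$ and $a$, but not on $t$, $t'$ or $z$.

\emph{Choice of the scales.} Let $J=\lceil1/\eps\rceil$. Choose $t_1<\dots<t_J$ such that the numbers $I_j=I(t_j)$ satisfy
\[
a(1-t_j)\le I_j^{-2},\qquad I_{j+1}\ge I_j/\eps,\qquad \eps I_1\ge C_1,\qquad \eps aI_1^2\ge C_2 .
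\]
Put $f_j=a(1-t_j)F_{t_j}$ and divide all weights by $H^3$. The total mass is then $\kappa(z)$. By \eqref{eq:firstmoment} we have $\int f_j\ge(1-13\eps)a$ for $z$ near $1$. For $i\le j$, \eqref{eq:compatible}, \eqref{eq:incompatible} and $1-t_it_j\ge1-t_i$ give
\[
\int f_if_j\le a\,\frac{(I_i+I_j+2C_1)^2}{I_j^2}+\frac{C_2}{I_iI_j}.
\]
So Lemma~\ref{lem:cs} applies and yields $\kappa(z)\ge(1-40\eps)a$. For small $\eps$ this contradicts the choice of $a$.
\end{proof}

\subsection{Determination of the singularity}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $\kappa_*=\liminf\kappa(z)$, which is positive by Lemma~\ref{lem:tripod}. For $0<a<\kappa_*$ and $z$ near $1$ we have
\[
-(H^{-2})'=\frac4z\,(\kappa-H^{-2})\ge4a .
\]
Integration gives $H(z)\le(4a(1-z))^{-1/2}$. If $\kappa_*=\infty$, the theorem follows, with limit zero.

Assume $\kappa_*<\infty$. By \eqref{eq:I} we get $(1-t)I(t)^2\le1/a$ for $t$ near $1$. Together with Proposition~\ref{prop:sharp} this shows $(1-t)I(t)^2\to1/\kappa_*$, that is, $\int_t^1H\sim\sqrt{(1-t)/\kappa_*}$. As $H$ is increasing, it follows that
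\[
H(z)\sim\bigl(4\kappa_*(1-z)\bigr)^{-1/2}.
\]
As $H'$ is increasing too, we have $H'(z)\lesssim(1-z)^{-3/2}$. Thus $\kappa$ is bounded, and Proposition~\ref{prop:atom} applies for all $z$ near $1$.

Now fix $x,y$ and let $0<a<\limsup I^{xy}(t)/I(t)$. Given $\eps$, take $E$ from Proposition~\ref{prop:atom}. Choose $t_1<\dots<t_J$ with $I^{xy}(t_j)\ge aI_j$, $I_{j+1}\ge I_j/\eps$ and $\eps I_1\ge C_1$. Consider the marked paths from $x$ to $y$, with weights divided by $H$, and put $f_j=aZ_{t_j}/I^{xy}(t_j)$. For $z$ near $1$ we have $\int f_j\ge(1-2\eps)a$. For $i\le j$, Lemma~\ref{lem:lasso}(ii) gives $\int f_if_j\le a(I_i+I_j+2C_1)/I_j$. From Lemma~\ref{lem:cs} we conclude that
\[
\liminf_{z\uparrow1}H_{xy}/H\ge\limsup_{t\uparrow1}I^{xy}/I .
\]
By \eqref{eq:I}, the ratio $I^{xy}(t)/I(t)$ is a weighted mean of the bounded function $H_{xy}/H$ over $[t,1)$. Hence it converges to a finite limit. The monotonicity of $H_{xy}$ completes the proof.
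\end{proof}

\section{The distribution of the length}\label{sec:length}

In this section $H$ may be bounded or not. For real $W\ge1$ set $M(W)=\sum_{n<W}h_n$, so that $M(W)\ge1$. We fix $\ell\ge1$ with $q^{*\ell}>0$ on $B\cup B^{-1}$. For $g\in B$ we then have
\begin{equation}\label{eq:timeshift}
p_{a+\ell}(e,g^{-1}v)\,p_{b+\ell}(g^{-1}v,e)\gtrsim p_a(e,v)\,p_b(v,e).
\end{equation}
We use $\sigma^0$-separation throughout. We also fix an integer $w_0\ge2\ell$ which is large in terms of $z_0$ and $\lambda_0$.

\subsection{Lengths in a short interval}

\begin{prop}\label{prop:window}
Uniformly in $N\ge0$ and $W\ge1$ we have $\sum_{N\le n<N+W}h_n\lesssim M(W)$.
\end{prop}

\begin{proof}
Let $w\ge w_0$ be an integer, let $\exp(-1/w)\le z<1$ and put $P_n=z^np_n$. Let $S$ be the maximum over $N$ of $\sum_{n=N}^{N+w}z^nh_n$, and let $N$ attain it. It suffices to prove $S\lesssim M(2w+1)$ uniformly in $z$. For $\beta\in\mathbb Z$ set
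\[
F_\beta(x,v)=\sum_nP_n(x,v)\exp(-|n-\beta|/w).
\]
With $Q$ acting on the first variable, we have $zQF_\beta\le F_{\beta+1}$ and $|\log(F_{\beta+1}/F_\beta)|\le1/w$. So $F_\beta(\cdot,v)\in\cS_{z\exp(-1/w)}\subset\cS_{z_0}$, and Lemma~\ref{lem:hell} applies to the sequence $f_n=F_{\beta-n}(\cdot,v)$.

Consider marked paths from $e$ to $e$. A contact at $x$ cuts such a path into pieces $e\to x\to v\to x\to e$, of lengths $d,a,b,c$ in this order. If $a+b$ and $c+d$ both lie in $[N,N+2w]$, we give the contact the value
\[
w^{-2}\sum_{|\beta-a|\le w,\ |\beta'-c|\le w}\sigma^0_x\bigl(F_\beta(\cdot,v),F_{\beta'}(\cdot,e)\bigr)\le9 .
\]
Otherwise its value is $0$. Let $Z$ be the sum of the values of all contacts. The paths with $Z>0$ have length in $[2N,2N+4w]$, so their total weight is at most $4S$.

\emph{First moment.} Fix $x,c,d,\beta'$ and translate $x$ to $e$. Take any $(v,a,b)$ with $a+b\in[N,N+w]$ and any $\beta\in[a,a+w]$. Lemma~\ref{lem:shift} provides $g\in B$ such that $F_\beta(\cdot,g^{-1}v)$ is separated from the second function. Replace $(v,a,b)$ by $(g^{-1}v,a+\ell,b+\ell)$. By \eqref{eq:timeshift} we obtain $\langle Z\rangle\gtrsim S^2$.

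\emph{Nested pairs.} Consider contacts $(i,j)$ and $(i',j')$ with $i\le i'$ and $j'\le j$. They cut the path into three closed marked paths. The outer and the inner one have lengths in $[N,N+2w]$, and the middle one has length at most $2w$. Such pairs contribute $\lesssim S^2M(2w+1)$ to $\langle Z^2\rangle$.

\emph{Crossing pairs.} Up to exchanging the two contacts, the remaining case is $i<i'$ and $j<j'$. The path then has the form
\[
e\xrightarrow{d}x\xrightarrow{n}y\xrightarrow{a}v\xrightarrow{b}x\xrightarrow{n'}y\xrightarrow{c}e .
\]
The length conditions force $|n-n'|\le2w$, $|a-(N-b-n)|\le2w$ and $|c-(N-d-n)|\le4w$. Bound the value of the contact at $x$ by $9$. The value of the contact at $y$ is at most $w^{-2}\sum_{|m|,|m'|\le5w}\sigma^0_y(f_n,g_n)$, where
\[
f_n=F_{N-b+m-n}(\cdot,v),\qquad g_n=F_{N-d+m'-n}(\cdot,e).
\]

Fix $x,v,b,d,m,m'$. The sum of $P_a(y,v)$ over the allowed $a$ is $\lesssim f_n(y)$, and the sum of $P_c(y,e)$ over the allowed $c$ is $\lesssim g_n(y)$. Put $n_0=\max(n-2w,0)$. By \eqref{eq:first},
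\[
\sum_{|n'-n|\le2w}P_{n'}(x,y)f_n(y)\lesssim\sum_{y'}P_{n_0}(x,y')\,G_{z\exp(-1/w)}(y',y)f_{n_0}(y)\lesssim\sum_{y'}P_{n_0}(x,y')f_{n_0}(y')\le f_0(x),
\]
and the same holds for $g$. Taking the geometric mean of these two bounds and using Lemma~\ref{lem:hell}, we see that the sum over $y,n,n',a,c$ is
\[
\lesssim\sqrt{f_0g_0}(x)\sum_{y,n}P_n(x,y)\sqrt{f_ng_n}(y)\,\sigma^0_y(f_n,g_n)\lesssim f_0(x)g_0(x)\lesssim F_{N-b}(x,v)F_{N-d}(x,e).
\]
Multiply by $P_d(e,x)P_b(v,x)$ and sum over $x,v,b,d$. The crossing pairs thus contribute
\[
\lesssim\Bigl(\sum_nz^nh_n\exp(-|n-N|/w)\Bigr)^2\lesssim S^2 .
\]

The Cauchy--Schwarz inequality now gives $S^4\lesssim S\cdot S^2M(2w+1)$.
\end{proof}

In particular,
\begin{equation}\label{eq:linear}
M(W')\lesssim\frac{W'}W\,M(W)\quad(W'\ge W),\qquad H(1-1/w)\lesssim M(w).
\end{equation}

\subsection{Fluctuations of the length between two points}

For an integer $w\ge w_0$ put $z=1-1/w$ and
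\[
\eta(w)=\frac1{wM(w)}\sum_{n<w}(n+1)h_n\in(0,1].
\]
Let $\nu_{xy}(n)=(n+1)z^np_n(x,y)/H_{xy}(z)$ be the law of the length of a marked path from $x$ to $y$. Let $\hat\nu_{xy}$ be its characteristic function.

\begin{lemma}\label{lem:char}
Uniformly in $x$, $y$ and $w$, we have $1-|\hat\nu_{xy}(\theta)|\gtrsim\theta^2w^2\eta(w)^2$ for $|\theta|\le1/w$. For $w=w_0$ this holds for all $|\theta|\le\pi$.
\end{lemma}

\begin{proof}
Write $\hat\nu_{xy}(\theta)=|\hat\nu_{xy}(\theta)|\zeta$ with $|\zeta|=1$, and put $A(n)=|\exp(\ii\theta n)-\zeta|$. Let $\E$ be the expectation for a random marked path, and let $n$ denote its length. Then $\E A(n)^2=2(1-|\hat\nu_{xy}(\theta)|)$.

If a contact encloses a closed marked path of length $j$, then
\[
|\exp(\ii\theta j)-1|\le A(n)+A(n-j).
\]
We sum this over all good contacts and take expectations.

On the left-hand side, fix the part of the path outside the contact. Apply Lemma~\ref{lem:shift} and \eqref{eq:timeshift} to all closed marked paths of length $m<w$. This produces good contacts with $j=m+2\ell\le2w$, for which $|\exp(\ii\theta j)-1|\gtrsim|\theta|(m+1)$ and $z^j\gtrsim1$. So the left-hand side is $\gtrsim|\theta|\,w\,\eta(w)M(w)$.

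On the right-hand side, Lemma~\ref{lem:lasso}(ii) gives $\E Z_1^2\lesssim H^2$. The first term therefore contributes $\E(Z_1A(n))\lesssim H(\E A(n)^2)^{1/2}$. Removing the enclosed path leaves a marked path from $x$ to $y$, so the second term contributes at most $H\,\E A(n)$. Since $H\lesssim M(w)$, the first assertion follows.

For the second assertion, use $|\exp(\ii\theta)-1|\le A(n)+A(n+1)$ and $\nu_{xy}(n+1)\ge zq(e)\nu_{xy}(n)$.
\end{proof}

We need a scale $w$ at which this bound is effective. For $W\ge4w_0$ let $m(W)$ be the least integer $m\ge1$ with $M(m)\ge\frac12M(\lfloor W/4\rfloor)$. Then $m(W)\le W/4$, and $M(W)\lesssim M(m(W))$ by \eqref{eq:linear}.

\begin{lemma}\label{lem:scale}
There is an integer $w\in[w_0,W/4]$ with $w\,\eta(w)^3\gtrsim m(W)$. If $W<8w_0$, one can take $w=w_0$.
\end{lemma}

\begin{proof}
If $m=m(W)\le2w_0$, take $w=w_0$. Otherwise put $s_j=\min(2^j(m-1),\lfloor W/4\rfloor)$. The differences $M(s_j)-M(s_{j-1})$ for $j\ge1$ add up to at least $\frac12M(\lfloor W/4\rfloor)$. So one of them is $\gtrsim2^{-j/3}M(\lfloor W/4\rfloor)$. For $w=s_j$ we then have $\eta(w)\gtrsim2^{-j/3}$ and $w\ge2^{j-1}(m-1)$.
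\end{proof}

\subsection{Smoothing}

Fix a smooth even function $\chi$ which equals $1$ on $[-2,2]$ and vanishes outside $[-4,4]$. Let $\check\chi$ be its inverse Fourier transform, a Schwartz function with integral $1$. For $W\ge4w_0$ the sequence $\Phi_W(n)=W^{-1}\check\chi(n/W)$ has Fourier series $\chi(W\theta)$ on $[-\pi,\pi]$. Put
\[
\Psi_W=\Phi_W-\Phi_{2W}\quad(W\ge8w_0),\qquad\Psi_W=\mathbf 1_{\{0\}}-\Phi_{2W}\quad(4w_0\le W<8w_0).
\]
The Fourier series of $\Psi_W$ vanishes for $|\theta|<1/W$, and in the first case also for $|\theta|>4/W$. Both $|\Phi_W(n)|$ and $|\Psi_W(n)|$ are $\lesssim W^{-1}(1+|n|/W)^{-4}$.

Now fix $x,y$. Put $g_n=(n+1)p_n(x,y)$ for $n\ge0$ and $g_n=0$ for $n<0$. Proposition~\ref{prop:window} holds for $g$ as well, so
\begin{equation}\label{eq:trivial}
|g*\Phi_W(N)|+|g*\Psi_W(N)|\lesssim M(W)/W .
\end{equation}

\begin{prop}\label{prop:smooth}
For $4w_0\le W\le N/4$ we have
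\[
|g*\Psi_W(N)|\lesssim\frac{M(W)\,W}{N\,m(W)} .
\]
\end{prop}

\begin{proof}
Take $w$ from Lemma~\ref{lem:scale}. Put $\eta=\eta(w)$, $z=1-1/w$, $R^2=Nw/W^2$ and $J=\lfloor N/(8w)\rfloor$. Let $\tau_1,\dots,\tau_J$ be independent with $\mathbb P(\tau_i=n)=(1-z)^2(n+1)z^n$. Let $\Sigma$ be their sum and $Y=\Sigma-\E\Sigma$. Then $\E\Sigma\le N/4$ and $\E Y^2\lesssim Nw$. For $L\in[W,N/4]$ we split
\[
g*\Psi_W(N)=\E\sum_np_n(x,y)\,\Xi(n),\qquad\Xi(n)=(n+1)\Psi_W(N-n),
\]
according to whether $|N-n+Y|\le L$ or not.

By Chebyshev's inequality and Proposition~\ref{prop:window}, the terms with $|N-n+Y|>L$ contribute
\[
\lesssim L^{-2}\sum_ng_n|\Psi_W(N-n)|\bigl((N-n)^2+\E Y^2\bigr)\lesssim\frac{M(W)}W\cdot\frac{W^2+Nw}{L^2}.
\]

For the other terms put $s=n-\Sigma$. The condition becomes $|N-s-\E\Sigma|\le L$, and it implies $n\ge s\ge N/2$. Cut the path into pieces of lengths $\tau_1,\dots,\tau_J,s$, and sum over the lengths $\tau_i$ for fixed cut points $x_0=x,x_1,\dots,x_J$. These terms then contribute
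\begin{equation}\label{eq:blocks}
\sum_s\sum_{x_1,\dots,x_J}p_s(x_J,y)\prod_{i=1}^J(1-z)^2H_{x_{i-1}x_i}(z)\ \sum_j\Xi(s+j)\,(\nu_{x_0x_1}*\dots*\nu_{x_{J-1}x_J})(j).
\end{equation}
The Fourier series of $\Xi$ has $L^1$-norm $\lesssim N/W$ and is supported where that of $\Psi_W$ is. By Lemma~\ref{lem:char}, the sum over $j$ is therefore $\lesssim(N/W)\exp(-c\eta^2R^2)$ in absolute value, for some $c>0$. If we replace this sum by $1$, then \eqref{eq:blocks} turns into
\[
\E\sum_{n:\ |N-n+Y|\le L}p_n(x,y)\lesssim\frac1N\cdot\frac LW\,M(W),
\]
again by Proposition~\ref{prop:window}. Altogether,
\[
|g*\Psi_W(N)|\lesssim\frac{M(W)}W\Bigl(\frac LW\exp(-c\eta^2R^2)+\frac{W^2+Nw}{L^2}\Bigr).
\]

Put $\xi=\eta^3R^2$, so that $\xi\gtrsim Nm(W)/W^2$. If $\xi\le1$, the assertion follows from \eqref{eq:trivial}. Otherwise $R\ge1$, and we choose $L=\min\bigl(N/4,\,WR\exp(c\eta^2R^2/3)\bigr)$. Since $R=(\eta R)^3/\xi$, the bracket is $\lesssim1/\xi+W/N$. Both terms are $\lesssim W^2/(Nm(W))$.
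\end{proof}

\section{Asymptotics of the transition probabilities}\label{sec:asympt}

It remains to combine Theorem~\ref{thm:sing} with Proposition~\ref{prop:smooth}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have to show that $\sqrt N\,g_N$ converges. We use Karamata's theorem \cite[Section~XIII.5]{Fe}: if a power series with nonnegative coefficients equals $(b+o(1))(1-z)^{-1/2}$ as $z\uparrow1$, then the sum of its first $t$ coefficients is $(2b+o(1))\sqrt{t/\pi}$. By Theorem~\ref{thm:sing} there is thus $a\ge0$ with
\[
\sum_{n<t}g_n=(2a+o(1))\sqrt t ,
\]
and $M(W)/\sqrt W$ converges as well. For $8w_0\le W_*\le N/4$ we have
\begin{equation}\label{eq:decomp}
g_N=g*\Phi_{W_*}(N)+\sum_Wg*\Psi_W(N),
\end{equation}
where $W$ runs through those of the numbers $W_*/2,W_*/4,\dots$ which are at least $4w_0$. Let $0<\delta<1/4$. We distinguish three cases.

\emph{Case 1: $M(W)/\sqrt W$ has a positive limit.} Then $m(W)\gtrsim W$. Take $W_*=\delta N$. By Proposition~\ref{prop:smooth}, the sum in \eqref{eq:decomp} is $\lesssim\sum_W\sqrt W/N\lesssim\sqrt{\delta/N}$. Summation by parts gives
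\[
\sqrt N\;g*\Phi_{\delta N}(N)\longrightarrow\frac a\delta\int_0^\infty s^{-1/2}\,\check\chi\Bigl(\frac{1-s}\delta\Bigr)\,ds\qquad(N\to\infty).
\]
The right-hand side tends to $a$ as $\delta\to0$. Hence $\sqrt N\,g_N\to a$.

\emph{Case 2: $M$ is bounded.} Take $W_*=\delta\sqrt N$. The sum in \eqref{eq:decomp} is $\lesssim\sum_WW/N\lesssim\delta/\sqrt N$. Since $g$ is summable, dominated convergence gives $g*\Phi_{W_*}(N)=o(N^{-1/2})$. Hence $\sqrt N\,g_N\to0$.

\emph{Case 3: $M$ is unbounded and $M(W)=o(\sqrt W)$.} Then $m(W)\to\infty$. Since $M(W)\lesssim M(m(W))$, it follows that $M(W)^2/m(W)\to0$. Put $r(W)=\sqrt N\,M(W)/W$. Let $W_*$ be the least number of the form $2^jw_0$, $j\ge2$, with $r(W_*)\le\delta$. For large $N$ it lies in $[8w_0,N/4]$. By \eqref{eq:trivial} and Proposition~\ref{prop:smooth},
\begin{equation}\label{eq:case3}
\sqrt N\,g_N\lesssim\delta+\sum_W\frac{M(W)\,W}{\sqrt N\,m(W)}=\delta+\sum_W\frac{M(W)^2}{m(W)}\cdot\frac1{r(W)},
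\end{equation}
and $r(W)>\delta$ in every term.

Let $D$ be a large constant. The terms with $m(W)>W/D$ add up to at most $D\sum_WM(W)/\sqrt N=o(1)$. If $m(W)\le W/D$, then $M(W)\lesssim M(W/D)$. For large $D$, \eqref{eq:linear} then gives $r(W)\le r(W')/2$ for all $1\le W'\le W/D$. Consequently, the sum of $1/r(W)$ over these $W$ is $\lesssim1/\delta$. As $M(W)^2/m(W)\to0$, and as each single term with fixed $W$ is $O(N^{-1/2})$, these terms also add up to $o(1)$. So \eqref{eq:case3} yields $\limsup\sqrt N\,g_N\lesssim\delta$, and $\sqrt N\,g_N\to0$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:main}, the constants $C(x)$ are positive if and only if the derivative of $\sum_n\mu^{*n}(e)r^n$ is not $o((\rho^{-1}-r)^{-1/2})$ as $r\uparrow\rho^{-1}$. For example, Gou\"ezel \cite[Theorem~3.1]{Go} shows that this derivative has exact order $(\rho^{-1}-r)^{-1/2}$ for every irreducible finitely supported measure on a non-elementary hyperbolic group which satisfies his strong uniform Ancona inequalities. For all such measures which are aperiodic, symmetric or not, we obtain $\mu^{*n}(x)\sim C(x)\rho^nn^{-3/2}$ with $C(x)>0$.
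\end{remark}

\section{Conclusion and perspectives}\label{sec:concl}

We have shown that a random walk on a non-amenable group has only two possible behaviours at the scale $\rho^nn^{-3/2}$. Either it obeys the tree-like local limit theorem, or its transition probabilities are of smaller order. The quotient $\kappa=T/H^3$ decides between them. If $H$ is unbounded and $\kappa_*=\liminf\kappa$ is finite, the proof gives $u_n\sim(4\pi\kappa_*)^{-1/2}n^{-3/2}$. In all other cases $u_n=o(n^{-3/2})$.

Two questions remain. First, our argument gives no rate of convergence, and it would be interesting to know under which moment conditions one can be obtained. Second, Lemma~\ref{lem:shift} relies on the group structure and can fail for transitive graphs with an amenable non-unimodular automorphism group. We expect that Theorem~\ref{thm:main} nevertheless extends to all irreducible aperiodic quasi-transitive Markov chains on non-amenable graphs.

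\end{document}
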